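\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
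\newcommand{\one}{\mathbf 1}
\newcommand{\vi}{\vskip 0.1in \noindent}

\begin{document}
\title[Subexponential growth and hyperfiniteness]{Borel Graphs of Subexponential Growth are Hyperfinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Borel graph of subexponential growth is hyperfinite, answering a question recorded by Conley, Jackson, Marks, Seward and Tucker-Drob. The same holds for increasing unions of such graphs. Consequently, Weiss's question has a positive answer for all Borel actions, free or not, of every countable group whose finitely generated subgroups have subexponential growth, and in particular of every group of intermediate growth. We also show that Borel graphs of subexponential growth admit Borel toasts and have asymptotic separation index at most one. The proof combines a Hardy inequality for the set left uncovered by three suitably chosen Borel packings with a least fixed point argument across scales.
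\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
A countable Borel equivalence relation on a standard Borel space $X$ is \textbf{hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes. By the theorem of Connes, Feldman and Weiss \cite{CFW}, an amenable relation becomes hyperfinite after a null set is discarded, for any given probability measure. Whether anything has to be discarded is a basic open problem of descriptive set theory.

\begin{conjecture}[\cite{Weiss,Kechris}]\label{main}
Every Borel amenable countable Borel equivalence relation is hyperfinite. In particular, so is the orbit relation of every Borel action of a countable amenable group.
\end{conjecture}

\noindent
The second assertion is known as Weiss's question. It has been confirmed for finitely generated groups of polynomial growth \cite{JKL}, abelian groups \cite{GJ}, locally nilpotent groups \cite{SS}, and polycyclic groups and groups of locally polynomial growth \cite{CJMST}.

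\vi
The simplest reason for a group or a graph to be amenable is that it grows subexponentially. Even this case of Conjecture \ref{main} has been open. The following question appears in \cite[p.~879]{CJMST20}.

\begin{question}\label{subexpq}
Is every Borel graph of uniformly subexponential growth hyperfinite?
\end{question}

\noindent
Bernshteyn and Yu \cite{BY} gave a positive answer for polynomial growth. The closest earlier result is due to Greb\'ik, Marks, Rozho\v n and Shinko \cite{GMRS}, who treated increasing unions of graphs of growth $\exp(O(r^\gamma))$ with $\gamma\approx 0.1523$. They also report an improvement by Yu to $\gamma\approx0.1716$. No group of intermediate growth is known to lie in this range; the exponent of the first Grigorchuk group is about $0.7674$ \cite{EZ}.

\vi
Elek and Tim\'ar \cite{ET} approached Conjecture \ref{main} from another side. They introduced \emph{uniformly Borel amenable} graphs, a class containing all Borel graphs of subexponential growth, and proved that these are \emph{randomized} hyperfinite. At each scale they produce a finite list of Borel packings, most of which cover any given point, and then choose from each list at random. This succeeds almost surely at each point, but a single choice need not succeed at all points. Later they showed that uniformly Borel amenable F\o lner graphs have Borel F\o lner tilings \cite{ET2}; for subexponential growth this was proved in \cite{GMRS}. Those tilings need not be nested.

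\subsection{Borel graphs of subexponential growth.}
Let $G$ be a Borel graph on $X$. We write $d=d_G$ for its path metric, which is infinite between different components, and $\cE_G$ for its connectedness relation. We call $G$ hyperfinite if $\cE_G$ is. The closed $r$-neighborhoods of a point and of a set are denoted by $B_r(x)$ and $B_r(A)$.

\begin{definition}[Subexponential growth]
The graph $G$ has \textbf{subexponential growth} if $V(r):=\sup_{x\in X}|B_r(x)|$ is finite for every $r$ and $\log V(r)=o(r)$.
\end{definition}

\noindent
Our main theorem answers Question \ref{subexpq}, with no assumption on the rate.

\begin{theorem}\label{hyperfinite}
Every Borel graph of subexponential growth is hyperfinite. More generally, if $G_0\subseteq G_1\subseteq\dots$ are Borel graphs of subexponential growth on $X$, then $\bigcup_jG_j$ is hyperfinite.
\end{theorem}

\noindent
A ball in a Schreier graph is no larger than the ball of the same radius in the Cayley graph. Applying the theorem to the Schreier graphs of an increasing sequence of finite symmetric sets that exhaust a group, we obtain the following.

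\begin{corollary}[Weiss's question for subexponential growth]\label{groups}
Let $\Gamma$ be a countable group all of whose finitely generated subgroups have subexponential growth. Then the orbit relation of every Borel action of $\Gamma$ is hyperfinite.
\end{corollary}

\noindent
The growth bounds may also have constants that depend on the point, as in \cite{GMRS}.

\begin{corollary}\label{pointwise}
Let $G_0\subseteq G_1\subseteq\dots$ be locally finite Borel graphs on $X$. Suppose that for each $j$ there is a nondecreasing function $v_j\ge1$ with $\log v_j(r)=o(r)$ such that $\sup_r|B^{G_j}_r(x)|/v_j(r)<\infty$ for every $x\in X$. Then $\bigcup_jG_j$ is hyperfinite.
\end{corollary}

\noindent
For a single graph we obtain a hyperfinite exhaustion of the kind most useful in Borel combinatorics (see \cite{GJKS,CJMST}).

\begin{definition}[Toast, separation index]
A \textbf{Borel $q$-toast} is a Borel family $\cT$ of finite sets, each inside one component of $G$, such that
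\begin{enumerate}
\item every finite subset of a component lies in some member of $\cT$;
\item for distinct $K,K'\in\cT$ we have $d(K,K')>q$, or $B_q(K)\subseteq K'$, or $B_q(K')\subseteq K$.
\end{enumerate}
The \textbf{$r$-components} of a set $A\subseteq X$ are the components of the graph on $A$ that joins points at distance at most $r$. The graph $G$ has \textbf{asymptotic separation index at most one} if for every $r$ there is a Borel set $A$ such that all $r$-components of $A$ and of $X\setminus A$ are finite.
\end{definition}

\begin{theorem}\label{toast}
A Borel graph of subexponential growth has a Borel $q$-toast for every $q\ge1$. In particular, its asymptotic separation index is at most one.
\end{theorem}

\noindent
By \cite[Section 8]{CJMST}, a locally finite Borel graph of asymptotic separation index at most one has Borel chromatic number at most $2\chi(G)-1$. So this bound holds for all Borel graphs of subexponential growth. For other consequences of finite asymptotic separation index see \cite{BW}.

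\subsection{Three packings and their defects.}
Following \cite{ET}, a \textbf{Borel packing} $\cP$ is a Borel family of disjoint nonempty finite sets, called \textbf{tiles}, of uniformly bounded diameter. The union of the tiles is denoted by $[\cP]$. The packing is \textbf{$r$-separated} if distinct tiles are at distance greater than $r$.

\vi
If a fixed number of $r$-separated Borel packings suffices to cover $X$ for every $r$, then $G$ has finite Borel asymptotic dimension and is hyperfinite \cite{CJMST}. This is not available for subexponential growth, since the Grigorchuk group has infinite asymptotic dimension. We will use just three packings and control the set that they miss.

\begin{definition}[Defect]
A Borel set $J\subseteq X$ is an \textbf{$r$-defect} if there are $r$-separated Borel packings $\cQ^1,\cQ^2,\cQ^3$ with $X\setminus J=[\cQ^1]\cup[\cQ^2]\cup[\cQ^3]$.
\end{definition}

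\begin{theorem}[Counting defects]\label{counting}
Let $G$ be a Borel graph of subexponential growth, $r\ge1$ and $\eps>0$. There are $r$-defects $J_1,J_2,\dots$, a constant $L\ge1$, and $\eps$-Lipschitz Borel functions
\[
0=h_0\le h_1\le h_2\le\dots\le L
\]
on $X$ such that $h_i(x)\ge h_{i-1}(x)+1$ whenever $x\in J_i$.
\end{theorem}

\noindent
Thus each point lies in at most $L$ of the infinitely many defects, and these occasions are counted by functions that are almost constant locally. No bound on the diameters of the tiles is asserted, and none will be needed. This is why the rate of growth plays no role. The counters $h_i$ replace the random choice of \cite{ET}: we let the counter at each scale decide which defect is used at the next smaller scale. The least solution of this infinite recursion covers \emph{every} point at infinitely many scales.

\vi
Several ingredients are adapted from elsewhere. The random projection in Lemma \ref{projection} goes back to Federer and Fleming \cite{FF}. Its use to bound the energy of a minimizer is modeled on the work of Hardt, Kinderlehrer and Lin on harmonic maps \cite{HKL}. Local improvement of Borel packings is used in \cite{ET}, and the proof that our improvements terminate follows Conley and Tamuz \cite{CT}. Minimizing repeatedly, each time with a weight given by a positive solution of the previous stability inequality, is an idea of Schoen and Yau \cite{SY}. The final passage from packings at widely separated scales to a toast is standard; compare \cite{CM,CJMST}.

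\vi
In Section \ref{hardysec} we construct one defect that satisfies a Hardy inequality. We iterate this in Section \ref{countsec} to prove Theorem \ref{counting}. The fixed point argument is in Section \ref{selectsec}. Theorems \ref{hyperfinite} and \ref{toast} and Corollary \ref{pointwise} are deduced in Section \ref{proofsec}, and Section \ref{further} lists what remains open.

\vi
Apart from the Lusin--Novikov theorem, the proofs use only the following consequence of \cite{KST}: if $G$ has bounded degree and $s>0$, then $X$ has a Borel coloring with finitely many colors in which distinct points of the same color are at distance greater than $s$. For a graph of subexponential growth and $\delta>0$ we put
\[
Z(\delta):=\sup_{x\in X}\sum_{y}e^{-\delta d(x,y)}\le\sum_{n\ge0}V(n)e^{-\delta n}<\infty,
\]
with the convention $e^{-\infty}=0$.

\section{A defect satisfying a Hardy inequality}\label{hardysec}
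\noindent
In this section and the next, $G$ is a Borel graph of subexponential growth and $r\ge1$ is fixed. For $w:X\to[0,\infty)$ and $f:X\to\R$ let
\[
\cD_w(f):=\sum_{x\in X}w(x)\sum_{y\in B_r(x)}\bigl(f(x)-f(y)\bigr)^2 .
\]
All norms $\|\cdot\|_p$ refer to the counting measure.

\begin{proposition}\label{hardy}
There is an absolute constant $C\ge1$ with the following property. For every bounded Borel function $w:X\to[0,\infty)$ and every $\eta>0$ there is an $r$-defect $J$ such that
\[
\sum_{x\in J}w(x)f(x)^2\le C\,\cD_w(f)+\eta\|f\|_2^2
\]
for all finitely supported $f:X\to\R$.
\end{proposition}

\noindent
We will take a map from $X$ to probability vectors with at most three atoms that nearly minimizes a local energy. The defect is the set where this map oscillates. The next lemma is the reason for the number three: a fourth atom can be removed at a bounded expected cost in energy. Let $\Delta_k(S)$ denote the set of probability vectors on a finite set $S$ with at most $k$ nonzero coordinates.

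\begin{lemma}\label{projection}
There is an absolute constant $K_0\ge1$ such that for every finite set $S$ there is a random partial map $\pi:\Delta_4(S)\to\Delta_3(S)$ with the following properties.
\begin{enumerate}
\item For each $p$, almost surely $\pi(p)$ is defined and $\supp\pi(p)\subseteq\supp p$. If $p\in\Delta_3(S)$, then $\pi(p)=p$.
\item For each $p$ there is a random variable $\Lambda_p$ with $\E\Lambda_p^2\le K_0$ such that $\|\pi(p)-\pi(p')\|_1\le\Lambda_p\|p-p'\|_1$ whenever $\pi(p)$ and $\pi(p')$ are defined.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda_c$, $c\in S$, be independent and uniform on $[1,2]$. Let $s(p)$ be the fourth largest of the numbers $\lambda_cp_c$, or $0$ if $|S|\le3$. Put
\[
\hat p_c:=\bigl(p_c-s(p)/\lambda_c\bigr)_+,\qquad g(p):=\|\hat p\|_1,\qquad \pi(p):=\hat p/g(p)\quad\text{if }g(p)>0.
\]
The vector $\hat p$ has at most three nonzero coordinates, all in $\supp p$, and $\hat p=p$ for $p\in\Delta_3(S)$. Since $|s(p)-s(p')|\le2\|p-p'\|_1$, each of the at most six nonzero coordinates of $\hat p-\hat p'$ has absolute value at most $3\|p-p'\|_1$. In any normed space,
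\begin{equation}\label{normalize}
\Bigl\|\frac{v}{\|v\|}-\frac{v'}{\|v'\|}\Bigr\|\le\frac{2\|v-v'\|}{\|v\|}.
\end{equation}
So the inequality in (2) holds with $\Lambda_p=36/g(p)$.

If $p\in\Delta_3(S)$, then $g(p)=1$. Suppose that $p$ has four atoms and $g(p)\le t\le1/16$. Then $0\le\lambda_cp_c-s(p)\le2t$ for each atom $c$. Some atom has mass at least $1/4$, so $s(p)\ge1/8$, and hence all four atoms have mass at least $1/16$. Given one of the four variables $\lambda_c$, each of the other three must therefore lie in a prescribed interval of length at most $64t$. It follows that $\mathbb P(g(p)\le t)\le\min\{1,(64t)^3\}$ for all $t>0$. In particular $g(p)>0$ almost surely, and
\[
\E\,g(p)^{-2}=\int_0^\infty2t^{-3}\,\mathbb P(g(p)\le t)\,dt\le3\cdot64^2 .\qedhere
\]
\end{proof}

\noindent
Call a map $u$ on $X$ \textbf{$R$-admissible} if $u(x)\in\Delta_3(B_R(x))$ for every $x$. We regard each $u(x)$ as a vector in $\ell^1(X)$ and define the \textbf{energy} of $u$ at $x$ by
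\[
e_u(x):=\max_{y\in B_r(x)}\|u(x)-u(y)\|_1^2\in[0,4].
\]

\begin{lemma}\label{stable}
Let $w:X\to[0,\infty)$ be bounded and Borel, and let $R,\tau>0$. There is a Borel $R$-admissible map $u$ such that
\begin{equation}\label{stability}
\sum_xw(x)\bigl(e_u(x)-e_v(x)\bigr)\le\tau
\end{equation}
for every $z\in X$ and every $R$-admissible $v$ that agrees with $u$ outside $B_R(z)$.
\end{lemma}

\begin{proof}
An \emph{improvement of $u$ at $z$} is an $R$-admissible map $v$ with rational coordinates that agrees with $u$ outside $B_R(z)$ and violates \eqref{stability}. It changes the energy only on $B_{R+r}(z)$. Its existence depends only on the values of $u$ on $B_{R+2r}(z)$.

Fix a finite Borel coloring in which distinct points of the same color are more than $2(R+r)$ apart. Start with $u_0(x)=\delta_x$ and run through the colors cyclically. To obtain $u_{n+1}$ from $u_n$, perform an improvement at every point of the current color where one exists. Each point has countably many candidates, so the choice can be made Borel. The balls $B_{R+r}(z)$ involved are disjoint, so on each of them the energy changes exactly as if only the improvement at $z$ had been made.

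Choose $\beta>0$ with $4\|w\|_\infty V(R+r)(e^{\beta(R+r)}-1)\le\tau/2$. Fix $o\in X$ and let
\[
\Phi_n:=\sum_xe^{-\beta d(o,x)}w(x)e_{u_n}(x)\in\bigl[0,\,4\|w\|_\infty Z(\beta)\bigr].
\]
For $x\in B_{R+r}(z)$ we have $|e^{-\beta d(o,x)}-e^{-\beta d(o,z)}|\le(e^{\beta(R+r)}-1)e^{-\beta d(o,z)}$. Hence an improvement at $z$ contributes at least $\frac\tau2e^{-\beta d(o,z)}$ to $\Phi_n-\Phi_{n+1}$. So $\Phi_n$ is nonincreasing, and it drops by at least $\tau/2$ whenever an improvement is made at $o$. This can happen only finitely often.

As $o$ was arbitrary, $u_n(x)$ is eventually constant for every $x$. The limit $u$ is Borel and $R$-admissible. If $u$ had an improvement at $z$, then so would $u_n$ for all large $n$, and infinitely many improvements would be made at $z$. Thus \eqref{stability} holds for all $v$ with rational coordinates. The general case follows by rational approximation with the same supports.
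\end{proof}

\noindent
We also need the well-known fact that subexponential growth implies Property A (see \cite{Tessera}).

\begin{lemma}\label{propA}
For every $\gamma>0$ there are $R>0$ and nonnegative unit vectors $\xi_x\in\ell^2(X)$ with $\supp\xi_x\subseteq B_R(x)$ such that $\|\xi_x-\xi_y\|_2^2\le\gamma$ whenever $d(x,y)\le r$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ with $16(e^{\delta r}-1)^2\le\gamma$, and then $R$ with $e^{-\delta R}Z(\delta)\le1/4$. Let $k_x:=e^{-\delta d(x,\cdot)}$ and $k'_x:=(k_x-e^{-\delta R})_+$. Then $\|k_x\|_2\ge1$ and $\|k_x-k'_x\|_2^2\le e^{-\delta R}Z(\delta)$, so $\|k'_x\|_2\ge\frac12\|k_x\|_2$. If $d(x,y)\le r$, then
\[
\|k'_x-k'_y\|_2\le\|k_x-k_y\|_2\le(e^{\delta r}-1)\|k_x\|_2 .
\]
By \eqref{normalize}, the vectors $\xi_x:=k'_x/\|k'_x\|_2$ are as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hardy}]
Let $\gamma,\tau>0$ be small numbers, to be specified below. Take $R$ and $\xi_x$ from Lemma \ref{propA}, and then $u$ from Lemma \ref{stable}. Put $K:=8K_0$ and $\theta:=1/(6(K+1))$.

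\vi
\emph{Step 1: test functions supported in a ball.} We show that there is an absolute constant $C_1\ge1$ such that
\begin{equation}\label{local}
\sum_xw(x)e_u(x)f(x)^2\le C_1\cD_w(f)+2\tau\|f\|_2^2
\end{equation}
whenever $f\ge0$ is supported in some ball $B_R(z)$. For $t>0$ define
\[
\chi_t(x):=\min\Bigl\{1,\frac{(f(x)-t)_+}{\theta t}\Bigr\},\qquad
p_t(x):=(1-\chi_t(x))\,u(x)+\chi_t(x)\,\delta_z .
\]
Each $p_t(x)$ has at most four atoms, and they lie in $B_R(x)$. Let $\pi$ be given by Lemma \ref{projection} for $S=B_{2R+2r}(z)$. Set $v_t(x):=\pi(p_t(x))$ on $B_{R+2r}(z)$ and $v_t:=u$ elsewhere. For fixed $t$, almost surely $v_t$ is $R$-admissible and agrees with $u$ wherever $\chi_t=0$. Hence it satisfies \eqref{stability}.

Let $a=a(x)$ and $b=b(x)$ be the minimum and maximum of $f$ on $B_r(x)$, and let $\alpha:=a/(1+\theta)$. There are three cases.
\begin{itemize}
\item If $t\le\alpha$, then $\chi_t=1$ on $B_r(x)$, so $e_{v_t}(x)=0$.
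\item If $t\ge b$, then $\chi_t=0$ on $B_r(x)$, so $e_{v_t}(x)=e_u(x)$.
\item Let $\alpha<t<b$. The oscillation of $\chi_t$ on $B_r(x)$ is at most
$\omega_t(x):=\min\{1,(b-a)/(\theta t)\}$. For $y\in B_r(x)$ this gives
\[
\|p_t(x)-p_t(y)\|_1\le\|u(x)-u(y)\|_1+2\omega_t(x).
\]
By Lemma \ref{projection}(2) with $p=p_t(x)$, we get $\E\,e_{v_t}(x)\le K(e_u(x)+\omega_t(x)^2)$.
\end{itemize}
Taking expectations in \eqref{stability}, we obtain
\[
\sum_xw\Bigl(e_u\one_{t\le\alpha}-K(e_u+\omega_t^2)\one_{\alpha<t<b}\Bigr)\le\tau .
\]
The sum has finitely many nonzero terms. Integrating against $2t\,dt$ over $(0,\|f\|_\infty)$ yields
\begin{equation}\label{integrated}
\sum_xw\,e_u\cdot\bigl(b^2-(K+1)(b^2-\alpha^2)\bigr)\le\tau\|f\|_\infty^2+K\sum_xw\int_\alpha^b\omega_t^2\,2t\,dt .
\end{equation}
Since $b-\alpha\le(b-a)+\theta b$, we have
\[
b^2-\alpha^2\le2b(b-a)+2\theta b^2\le3\theta b^2+(b-a)^2/\theta .
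\]
By the choice of $\theta$, the factor in parentheses on the left of \eqref{integrated} is at least $\frac12f(x)^2-(K+1)(b-a)^2/\theta$.

The integral on the right is at most $4(b-a)^2/\theta^2$. Indeed, if $b\ge2a$, then it is at most $b^2\le4(b-a)^2$. If $b<2a$, then $b/\alpha<4$, and it is at most $2\ln4\cdot(b-a)^2/\theta^2$. Using $e_u\le4$, we conclude that
\[
\frac12\sum_xw\,e_uf^2\le\tau\|f\|_2^2+\Bigl(\frac{4(K+1)}\theta+\frac{4K}{\theta^2}\Bigr)\sum_xw\,(b-a)^2 .
\]
The last sum is at most $4\cD_w(f)$, which proves \eqref{local}.

\vi
\emph{Step 2: all test functions.} Let $f$ be finitely supported and put $f_z(x):=|f(x)|\,\xi_x(z)$. Then $f_z$ is supported in $B_R(z)$, and $\sum_zf_z^2=f^2$. If $d(x,y)\le r$, then
\[
\sum_z\bigl(f_z(x)-f_z(y)\bigr)^2=\bigl\||f(x)|\xi_x-|f(y)|\xi_y\bigr\|_2^2\le2\bigl(f(x)-f(y)\bigr)^2+2\gamma f(x)^2 .
\]
Summing \eqref{local} over the functions $f_z$ gives
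\[
\sum_xw\,e_uf^2\le2C_1\cD_w(f)+\bigl(2C_1\gamma V(r)\|w\|_\infty+2\tau\bigr)\|f\|_2^2 .
\]
Choose $\gamma$ and $\tau$ so that the coefficient of $\|f\|_2^2$ is at most $\eta/18^2$. Then the Borel set
\[
J:=\{x:e_u(x)\ge18^{-2}\}
\]
satisfies the required inequality with $C=2\cdot18^2C_1$.

\vi
\emph{Step 3: $J$ is an $r$-defect.} For $x\notin J$, let $a_1\ge a_2\ge a_3\ge a_4=0$ be the largest coordinates of $u(x)$, padded with zeros. Since $a_1\ge1/3$, there is a least $c(x)\in\{1,2,3\}$ with $a_{c(x)}-a_{c(x)+1}\ge1/9$. Let $T(x)$ be the set of the $c(x)$ heaviest atoms of $u(x)$.

Let $\cQ^c$ consist of the nonempty fibers of the map $T$ on $\{x\notin J:c(x)=c\}$. Since $T(x)\subseteq B_R(x)$, these fibers have diameter at most $2R$. Suppose that $x,y\notin J$, $c(x)=c(y)$ and $d(x,y)\le r$. Every coordinate of $u(y)$ differs from the corresponding coordinate of $u(x)$ by less than $1/18$, so $T(y)=T(x)$. Hence $\cQ^1,\cQ^2,\cQ^3$ are $r$-separated Borel packings whose tiles have union $X\setminus J$.
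\end{proof}

\section{The proof of Theorem \ref{counting}}\label{countsec}
\noindent
Adding up $n$ inequalities from Proposition \ref{hardy} would give the constant $nC$. We avoid this loss by choosing each weight with the help of a positive solution of a Schr\"odinger equation. Identity \eqref{groundstate} below is the usual ground state transform (see \cite{KPP}).

\begin{lemma}\label{solution}
Let $m:X\to[1,\infty)$ and $U:X\to\R$ be bounded Borel functions and let $A,\kappa>0$. Suppose that
\[
Q(f):=A\,\cD_m(f)+\sum_xU(x)f(x)^2\ge\kappa\|f\|_2^2
\]
for all finitely supported $f$. Then there is a bounded Borel function $\phi$ with $\inf\phi>0$ such that
\begin{equation}\label{equation}
A\sum_{y\in B_r(x)}\bigl(m(x)+m(y)\bigr)\bigl(\phi(x)-\phi(y)\bigr)+U(x)\phi(x)=1
\end{equation}
for all $x$. Moreover, for every finitely supported $g$,
\begin{equation}\label{groundstate}
Q(\phi g)=A\sum_x\sum_{y\in B_r(x)}m(x)\phi(x)\phi(y)\bigl(g(x)-g(y)\bigr)^2+\sum_x\phi(x)g(x)^2 .
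\end{equation}
\end{lemma}

\begin{proof}
Write $(H\phi)(x)$ for the left side of \eqref{equation}. The matrix of $H$ is symmetric, its off-diagonal entries are nonpositive, and its absolute row sums are bounded by some $M>\kappa$. Also $\langle Hf,f\rangle=Q(f)$. So $H$ is a self-adjoint operator on $\ell^2(X)$ with spectrum in $[\kappa,M]$. The matrix $P:=I-H/M$ has nonnegative entries, $\|P\|\le1-\kappa/M$, and $P(x,y)=0$ if $d(x,y)>r$. Therefore
\[
0\le(P^n\one)(x)=\langle P^n\one_{B_{nr}(x)},\delta_x\rangle\le(1-\kappa/M)^n\,V(nr)^{1/2}.
\]
By subexponential growth, the series $\phi:=M^{-1}\sum_{n\ge0}P^n\one$ converges uniformly. Its sum is bounded and Borel, $\phi\ge1/M$, and $H\phi=M(I-P)\phi=\one$.

For \eqref{groundstate}, use the identity
\begin{multline*}
\bigl(\phi(x)g(x)-\phi(y)g(y)\bigr)^2=\phi(x)\phi(y)\bigl(g(x)-g(y)\bigr)^2\\
+\bigl(\phi(x)-\phi(y)\bigr)\bigl(\phi(x)g(x)^2-\phi(y)g(y)^2\bigr).
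\end{multline*}
Multiply it by $Am(x)$ and sum over the ordered pairs with $d(x,y)\le r$. The last terms, together with $\sum U\phi^2g^2$, add up to $\sum\phi g^2H\phi=\sum\phi g^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counting}]
As $\eps$ is arbitrary, it is enough to make the functions $h_i$ $2\eps$-Lipschitz. With $C$ from Proposition \ref{hardy}, set
\[
\Theta:=(1+e^{\eps r})V(r)+1,\qquad A:=C\Theta .
\]
We choose the defects one at a time. Starting from $\nu_0=0$ and $m_0=1$, they determine the functions
\begin{equation}\label{recursion}
\nu_i:=\nu_{i-1}+m_{i-1}\one_{J_i},\qquad m_i(x):=1+\sum_ye^{-\eps d(x,y)}\nu_i(y).
\end{equation}
Whatever the Borel sets $J_i$ are, each $\nu_i$ and $m_i$ is bounded and Borel, and
\begin{equation}\label{mprops}
m_i\ge m_{i-1},\qquad m_i\ge2m_{i-1}\ \text{ on }J_i,\qquad m_i(x)\le e^{\eps d(x,y)}m_i(y).
\end{equation}
So the functions $h_i:=\log_2m_i$ will be as required, provided that the $m_i$ have a common upper bound.

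\vi
\emph{Step 1: the choice of the defects.} We arrange that for all finitely supported $f$,
\begin{equation}\label{invariant}
\sum_x\nu_i(x)f(x)^2\le A\,\cD_{m_i}(f)+(1-2^{-i})\|f\|_2^2 .
\end{equation}
This is trivial for $i=0$. Suppose that it holds for $i$. Then Lemma \ref{solution} applies with
\[
m:=m_i,\qquad U:=1-2^{-i-1}-\nu_i,\qquad\kappa:=2^{-i-1}.
\]
Let $Q$ and $\phi$ be as in that lemma, and let $d(x,y)\le r$. Equation \eqref{equation} at the point $y$, together with $\phi>0$ and $U\le1$, gives
\begin{align*}
A\,m(y)\phi(x)&\le A\sum_{z\in B_r(y)}\bigl(m(y)+m(z)\bigr)\phi(z)\\
&\le\Bigl(1+A\sum_{z\in B_r(y)}\bigl(m(y)+m(z)\bigr)\Bigr)\phi(y)\le A\,m(y)\,\Theta\,\phi(y).
\end{align*}
The last inequality uses \eqref{mprops} and $Am(y)\ge1$. Thus $\phi(y)\ge\phi(x)/\Theta$. With $w:=m\phi^2$ and $\eta:=\inf\phi$, identity \eqref{groundstate} now shows that
\[
Q(\phi g)\ge C\,\cD_w(g)+\eta\|g\|_2^2 .
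\]
Let $J_{i+1}$ be the $r$-defect given by Proposition \ref{hardy} for this $w$ and $\eta$. For finitely supported $f$, put $g:=f/\phi$. Then
\[
\sum_{x\in J_{i+1}}m_if^2=\sum_{x\in J_{i+1}}wg^2\le Q(f)=A\,\cD_{m_i}(f)+(1-2^{-i-1})\|f\|_2^2-\sum_x\nu_if^2 .
\]
Since $\cD_{m_i}\le\cD_{m_{i+1}}$, this gives \eqref{invariant} for $i+1$.

\vi
\emph{Step 2: the common bound.} For fixed $i$, both sides of \eqref{invariant} are bounded quadratic forms, so it holds for all $f\in\ell^2(X)$. Choose $0<\delta\le\eps/4$ such that
\[
Z(\eps/2)\,A\,V(r)\,(e^{\delta r}-1)^2\le\tfrac12 .
\]
Fix $o\in X$, and let $f:=e^{-\delta d(o,\cdot)}$ and $S:=\sum_xm_i(x)f(x)^2$. We have $\|f\|_2^2\le Z(2\delta)$, so $S$ is finite. For $d(x,y)\le r$ we have $|f(x)-f(y)|\le(e^{\delta r}-1)f(x)$, whence
\[
\cD_{m_i}(f)\le V(r)(e^{\delta r}-1)^2S .
\]
Moreover, $e^{-\eps d(x,y)}f(x)^2\le e^{-\eps d(x,y)/2}f(y)^2$ for all $x,y$. By \eqref{recursion} and \eqref{invariant},
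\begin{align*}
S&\le\|f\|_2^2+Z(\eps/2)\sum_y\nu_i(y)f(y)^2\\
&\le\bigl(1+Z(\eps/2)\bigr)\|f\|_2^2+Z(\eps/2)\,A\,\cD_{m_i}(f)
\le\bigl(1+Z(\eps/2)\bigr)Z(2\delta)+\tfrac12S .
\end{align*}
Therefore $m_i(o)\le S\le2(1+Z(\eps/2))Z(2\delta)$. This bound depends on neither $i$ nor $o$.
\end{proof}

\section{Covering every point at infinitely many scales}\label{selectsec}
\noindent
Let $G_0\subseteq G_1\subseteq\dots$ be Borel graphs of subexponential growth on $X$, with metrics $d_0\ge d_1\ge\dots$. For a single graph, take all $G_j$ equal.

\begin{proposition}\label{selection}
Let $q\ge1$. There are numbers $r_j\ge100q$ and $D_j\ge0$ with
\begin{equation}\label{scales}
r_{j+2}\ge100(r_j+D_j),
\end{equation}
and Borel packings $\cP_j^1,\dots,\cP_j^6$ of $G_j$, such that
\begin{enumerate}
\item with respect to $d_j$, each $\cP_j^k$ is $r_j$-separated and has tiles of diameter at most $D_j$;
\item every $x\in X$ belongs to $[\cP_j^1]\cup\dots\cup[\cP_j^6]$ for infinitely many $j$.
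\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the scales.} At stage $j=0,1,\dots$ we choose $r_j$ and $\eps_j$ and apply Theorem \ref{counting} to $G_j$ with these parameters. It gives $r_j$-defects $J_{j,i}$ for $i\ge1$, functions $h_{j,i}$ for $i\ge0$, and a bound $L_j$. For each $i$, fix packings $\cQ^1_{j,i},\cQ^2_{j,i},\cQ^3_{j,i}$ which show that $J_{j,i}$ is an $r_j$-defect. After stage $j+1$, let $D_j$ be an upper bound for the $d_j$-diameters of the tiles in the finitely many packings
\[
\cQ^c_{j,i},\qquad c\in\{1,2,3\},\quad 1\le i\le1+2L_{j+1}.
\]
The parameters are $r_0=r_1=100q$, $\eps_0=1$, and
\begin{equation}\label{parameters}
\eps_{j+1}:=\min\Bigl\{\frac1{3r_j},\,\frac{\eps_j}{6L_j}\Bigr\},\qquad r_{j+2}:=100(r_j+D_j).
\end{equation}
The number $D_j$ depends on stage $j+1$, but it is first used at stage $j+2$, so these choices are not circular.

\vi
\emph{Step 2: the recursion.} Define $h_j(s,x)$ for real $s$ as follows. It is $0$ for $s\le0$, it equals $h_{j,i}(x)$ at each integer $s=i\ge0$, and it is affine in $s$ between consecutive integers. Put
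\[
F_j(s,x):=1+h_j(s,x)+h_j(s-1,x)\in[1,\,1+2L_j].
\]
The Borel function $F_j$ is nondecreasing and $2L_j$-Lipschitz in $s$. It is $2\eps_j$-Lipschitz in $x$ with respect to $d_j$. If $s\ge1$ and $i=\lfloor s\rfloor$, then
\[
F_j(s,x)-F_j(s-1,x)=h_j(s,x)-h_j(s-2,x)\ge h_{j,i}(x)-h_{j,i-1}(x).
\]
In particular,
\begin{equation}\label{jump}
x\in J_{j,\lfloor s\rfloor}\quad\Longrightarrow\quad F_j(s-1,x)\le F_j(s,x)-1 .
\end{equation}
For $N\ge0$ define functions $\sigma_j^N$, $0\le j\le N$, by downward recursion:
\[
\sigma_N^N:=0,\qquad\sigma_j^N(x):=F_{j+1}\bigl(\sigma_{j+1}^N(x),x\bigr).
\]
We have $\sigma_N^{N+1}\ge\sigma_N^N$, so monotonicity gives $\sigma_j^{N+1}\ge\sigma_j^N$ for all $j\le N$. Hence the pointwise limits $\sigma_j:=\lim_N\sigma_j^N$ exist and are Borel. They satisfy
\begin{equation}\label{fixedpoint}
\sigma_j(x)=F_{j+1}\bigl(\sigma_{j+1}(x),x\bigr)\in[1,\,1+2L_{j+1}].
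\end{equation}
By downward induction, $\sigma_j^N$ is $3\eps_{j+1}$-Lipschitz with respect to $d_j$. Indeed, this is clear for $j=N$, and if it holds for $j+1$, then \eqref{parameters} gives
\[
|\sigma_j^N(x)-\sigma_j^N(y)|\le\bigl(2\eps_{j+1}+2L_{j+1}\cdot3\eps_{j+2}\bigr)d_{j+1}(x,y)\le3\eps_{j+1}d_j(x,y).
\]
Passing to the limit and using \eqref{parameters} again, we get
\begin{equation}\label{slow}
d_j(x,y)\le r_j\quad\Longrightarrow\quad|\sigma_j(x)-\sigma_j(y)|\le1 .
\end{equation}

\vi
\emph{Step 3: the packings.} For $b\in\{0,1\}$ and $c\in\{1,2,3\}$, let $\cP_j^{3b+c}$ consist of the nonempty sets
\[
T\cap\{x:\lfloor\sigma_j(x)\rfloor=i\},\qquad i\equiv b\pmod2,\quad T\in\cQ^c_{j,i}.
\]
By \eqref{fixedpoint} and the definition of $D_j$, they have $d_j$-diameter at most $D_j$. Two distinct tiles with the same $i$ are more than $r_j$ apart, because $\cQ^c_{j,i}$ is $r_j$-separated. For points in tiles with different $i$ of the same parity, the values of $\sigma_j$ differ by more than $1$. So such tiles are more than $r_j$ apart by \eqref{slow}. This proves (1). Also,
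\[
[\cP_j^1]\cup\dots\cup[\cP_j^6]=\bigl\{x:x\notin J_{j,\lfloor\sigma_j(x)\rfloor}\bigr\}.
\]

\vi
\emph{Step 4: no point is eventually missed.} Suppose that (2) fails at $x$. Then there is $j_0$ such that $x\in J_{j,\lfloor\sigma_j(x)\rfloor}$ for all $j>j_0$. Let $N>j_0$. We claim that
\begin{equation}\label{gap}
\sigma_j^N(x)\le\sigma_j(x)-1\qquad\text{for }j_0\le j\le N .
\end{equation}
For $j=N$ this holds because $\sigma_N\ge1$. If it holds for some $j>j_0$, then monotonicity, \eqref{jump} and \eqref{fixedpoint} give
\[
\sigma_{j-1}^N(x)\le F_j\bigl(\sigma_j(x)-1,x\bigr)\le F_j\bigl(\sigma_j(x),x\bigr)-1=\sigma_{j-1}(x)-1 .
\]
This proves \eqref{gap}. Taking $j=j_0$ and letting $N\to\infty$ contradicts the definition of $\sigma_{j_0}$.
\end{proof}

\section{The proofs of Theorems \ref{hyperfinite} and \ref{toast}}\label{proofsec}
\noindent
Both proofs begin with the same reduction. Let $\cE$ be the connectedness relation of $\bigcup_jG_j$, and apply Proposition \ref{selection}, with $q=1$ in the case of Theorem \ref{hyperfinite}. For $b\in\{0,1\}$ and $1\le k\le6$, let $X_{b,k}$ be the $\cE$-saturation of the set of points that lie in $[\cP^k_{2n+b}]$ for infinitely many $n$. These twelve invariant Borel sets cover $X$. After making them disjoint, we may work on each one separately.

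On such a set we keep only the packings $\cP^k_{2n+b}$ and renumber the index $2n+b$ as $n$. We are then in the following situation.
\begin{itemize}
\item $\cP_n$ is a Borel packing which is $r_n$-separated and has tiles of diameter at most $D_n$, with respect to $d_n$.
\item $r_n\ge100q$ and $r_{n+1}\ge100a_n$, where $a_n:=r_n+D_n$.
\item Every $\cE$-class contains a point that lies in $[\cP_n]$ for infinitely many $n$.
\end{itemize}
For $P\in\cP_n$, let $P^+$ be its $r_n/4$-neighborhood with respect to $d_n$. If $x$ and $y$ are $\cE$-equivalent, then $d_n(x,y)$ is eventually finite and nonincreasing, while $r_n\to\infty$. Hence
\begin{equation}\label{exhaust}
\text{every finite subset of an $\cE$-class lies in some $P^+$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{hyperfinite}]
Let $\cE_n$ be the smallest equivalence relation for which each set $P^+$, with $P\in\cP_m$ and $m\le n$, lies in one class. These relations are Borel and increasing. Their union is $\cE$ by \eqref{exhaust}. We show by induction that the $\cE_n$-classes have $d_n$-diameter at most $a_n$, and so are finite.

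The sets $P^+$, $P\in\cP_n$, have diameter at most $D_n+r_n/2$ and are more than $r_n/2$ apart. This settles the case $n=0$. For $n\ge1$, the $\cE_{n-1}$-classes have $d_n$-diameter at most $a_{n-1}\le r_n/100$, so none of them meets two of these sets. An $\cE_n$-class is therefore either an $\cE_{n-1}$-class or the $\cE_{n-1}$-saturation of a single $P^+$. Its diameter is at most $D_n+r_n/2+r_n/50\le a_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{toast}]
Now all the metrics $d_n$ equal $d$. By induction on $n$, we assign to each $P\in\cP_n$ a \emph{piece of level $n$}, which contains $P^+$ and is contained in $B_{r_n/3}(P)$. Pieces of level $n$ will thus have diameter at most $a_n$ and be more than $r_n/3$ apart.

Given $P\in\cP_n$, put $T_n:=P^+$. For $m=n-1,\dots,0$ let
\[
T_m:=T_{m+1}\cup\bigcup\bigl\{B_q(K):K\text{ a piece of level }m,\ d(K,T_{m+1})\le r_m/10\bigr\}.
\]
The piece assigned to $P$ is $T_0$. We have $T_m\subseteq B_{2a_m}(T_{m+1})$ and $\sum_{i<m}2a_i\le r_m/25$. Hence
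\begin{equation}\label{drift}
T_0\subseteq B_{r_m/25}(T_m)\qquad\text{for }0\le m\le n .
\end{equation}
For $m=n$ this gives $T_0\subseteq B_{r_n/3}(P)$, as required.

Let $K$ be a piece of level $m<n$. If $d(K,T_{m+1})\le r_m/10$, then $B_q(K)\subseteq T_0$. Otherwise $d(K,T_m)>r_m/10$, since the other pieces of level $m$ are more than $r_m/3$ away from $K$. In this case \eqref{drift} gives $d(K,T_0)>r_m/10-r_m/25>q$. Together with \eqref{exhaust}, this shows that the pieces form a Borel $q$-toast.

Finally, given $r\ge1$, take a Borel $3r$-toast $\cT$ and let $A:=\bigcup_{K\in\cT}(B_r(K)\setminus K)$. The finite sets $B_r(K)\setminus K$ are more than $r$ apart, so the $r$-components of $A$ are finite. An $r$-component of $X\setminus A$ meets some $K\in\cT$. It is then contained in $K$, since a step of length at most $r$ out of $K$ lands in $A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pointwise}]
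Let $Y_{j,k}$ be the Borel set of points $x$ with $|B^{G_j}_r(x)|\le kv_j(r)$ for all integers $r\ge0$. Let $H_k$ be the union, over $j\le k$, of the subgraphs of $G_j$ induced on $Y_{j,k}$. The graphs $H_k$ increase to $\bigcup_jG_j$.

Consider an $H_k$-path of positive length at most $r$ from $x$ to $y$, and let $j$ be the largest index needed for its edges. Then $y\in B^{G_j}_r(x)$, and this ball contains a point of $Y_{j,k}$. So it has at most $kv_j(2r)$ elements. It follows that
\[
|B_r^{H_k}(x)|\le1+\sum_{j\le k}kv_j(2r).
\]
Thus each $H_k$ has subexponential growth, and Theorem \ref{hyperfinite} applies.
\end{proof}

\section{Questions and some remarks}\label{further}
\noindent
The proofs of Theorems \ref{hyperfinite}--\ref{counting} never use that $d$ is a path metric. They apply unchanged to Borel extended metrics of uniformly subexponential volume growth, in the sense of \cite{GMRS}.

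\vi
We have not settled Conjecture \ref{main} for general uniformly Borel amenable graphs, or for amenable groups of exponential growth. Proposition \ref{selection} and the deduction of Theorems \ref{hyperfinite} and \ref{toast} need only local finiteness and the conclusion of Theorem \ref{counting}. That conclusion is therefore a sufficient condition for hyperfiniteness, also for increasing unions. Our proof of it uses the growth assumption several times. The decisive use is in its last step, where $e^{-\delta d(o,\cdot)}$ must be square summable for a very small $\delta$.

\begin{question}
Which uniformly Borel amenable graphs of exponential growth satisfy the conclusion of Theorem \ref{counting}, possibly with three packings replaced by another fixed number?
\end{question}

\noindent
In Corollary \ref{pointwise} the constants may depend on the point, but each graph has a single subexponential rate.

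\begin{question}
Let $G$ be a bounded-degree Borel graph with $\log|B_r(x)|=o(r)$ for each $x$, with no uniformity in $x$. Is $G$ hyperfinite?
\end{question}

\end{document}
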